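\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}

\title{Patterns of consecutive sums of two squares to growing moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sums of two squares, Sieve methods, Arithmetic progressions}

\begin{document}

\begin{abstract}
We study how early, and how often, a prescribed pattern of $r$ residue classes modulo $q$ appears among consecutive sums of two squares. Every admissible pattern of reduced classes appears below $x$, uniformly for $q\le(\log x)^{1/2-\varepsilon}$ and $r\le c_\varepsilon\log\log x/\log\log\log x$. For all admissible patterns the same holds with $1/3$ in place of $1/2$. For fixed $q$, patterns with two runs appear up to length $(\log x)^{1/2-\varepsilon}$. For fixed $r$ and prime $q\le c\sqrt{\log x}$, every reduced pattern appears, and all but a small proportion appear with at least a constant multiple of the expected frequency. The range of $q$ in the last statement is best possible.
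\end{abstract}
\maketitle

\section{Introduction}

Shiu \cite{Shiu} proved that every reduced residue class modulo $q$ contains arbitrarily long strings of consecutive primes. Once such strings are known to exist, one asks how soon they appear: how large may the modulus $q$ and the length $r$ be if the string is to lie below $x$? Maynard \cite[Theorem 3.3]{May} treated $q\le(\log x)^{1-\varepsilon}$ and $r\le c_\varepsilon\log\log x$, and found that a proportion $\gg_\varepsilon(2q)^{-\exp(Cr)}$ of the primes begin such a string. For non-constant patterns of primes, even existence is open in general.

This paper concerns the same question of uniformity for arbitrary patterns of sums of two squares. Let $\E=\{E_1<E_2<\cdots\}$ be the set of positive sums of two squares and let $N(x)$ count its elements up to $x$, so that $N(x)\asymp x/\sqrt{\log x}$ by Landau's theorem. A class modulo $q$ is \emph{admissible} if it meets $\E$. For a tuple $\ba=[a_1,\dots,a_r]$ of admissible classes, put
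\[
N(x;q,\ba):=\#\{E_n\le x: E_{n+j-1}\equiv a_j \bmod q\ \text{ for } 1\le j\le r\}.
\]
Kimmel and Kuperberg \cite{KK1} showed that $N(x;q,\ba)\to\infty$ in two cases. One is $r=3$. In the other, $q$ is odd and $\ba=[a,\dots,a,a',\dots,a']$ consists of two runs of reduced classes. For two runs and squarefree $q$ they later obtained $N(x;q,\ba)\gg N(x)$ \cite{KK2}. Both papers keep $q$ and $\ba$ fixed. David, Devin, Nam and Schlitt \cite{DDNS} give conjectural asymptotics for prime $q\equiv1\bmod4$, with leading term $q^{-r}N(x)$.

Our first theorem covers every modulus and every admissible tuple, and lets both vary with $x$. Let $q^*$ be $q$ multiplied by each prime $\ell\equiv3\bmod4$ such that $\ell^e\|q$ with $e$ odd and $\ell^e$ divides some $a_j$. Thus $q\le q^*\le q^2$, and $q^*=q$ for reduced classes. Some such correction is natural: for a prime $q\equiv 3\bmod 4$, the tuple $[0,0]$ forces a gap of at least $q^2$.

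\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $q\ge1$ and $r\ge2$, let $\ba$ be any $r$-tuple of admissible classes modulo $q$, and put
\[
Y=qq^*(r\log 3q)^{Cr}.
\]
\begin{enumerate}[(a)]
\item If $\log x\ge Y$, then $N(x;q,\ba)\ge x^{9/10}$. This holds even if only strings with $E_{n+r-1}-E_n\le Y$ are counted.
\item If $\log x\ge(2q)^{r^C}$, then $N(x;q,\ba)\ge(2q)^{-r^C}N(x)$.
\end{enumerate}
\end{theorem}

For large $x$ and $r\le c_\varepsilon\log\log x/\log\log\log x$, part (a) gives every admissible tuple of reduced classes to every modulus $q\le(\log x)^{1/2-\varepsilon}$. It gives every admissible tuple when $q\le(\log x)^{1/3-\varepsilon}$. For the two-run tuples of \cite{KK1}, the length can be a power of $\log x$.

\begin{theorem}\label{thm:two}
If $\ba=[a,\dots,a,a',\dots,a']$ with $a,a'$ admissible, then Theorem \ref{thm:main}(a) holds with $Y=Cq^*r^2(\log 3qr)^2$.
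\end{theorem}

For prime moduli and fixed length we can remove the logarithmic factors, and say much more about most tuples.

\begin{theorem}\label{thm:prime}
Let $r\ge2$ and $0<\beta<1$. There is $c=c(r,\beta)>0$ such that, for every odd prime $q$, the $(q-1)^r$ tuples $\ba$ of nonzero classes modulo $q$ have the following properties.
\begin{enumerate}[(a)]
\item If $q\le c\sqrt{\log x}$, all of them satisfy $N(x;q,\ba)\ge x^{9/10}$.
\item If $q\le c\sqrt{\log x}$, all but at most $\beta(q-1)^r$ satisfy $N(x;q,\ba)\ge c\,q^{-r}N(x)$.
\item If $q\le c\log x$, all but at most $\beta(q-1)^r$ satisfy $N(x;q,\ba)\ge1$.
\end{enumerate}
\end{theorem}

The range in (b) is optimal. Indeed, all but $O(\varepsilon q^r+q^{r-1})$ tuples force $E_{n+1}-E_n\ge\varepsilon q$, and at most $x/(\varepsilon q)+1$ of the $E_n\le x$ are followed by such a gap. So if $q/\sqrt{\log x}\to\infty$, the bound in (b) fails for almost all tuples, whatever the constant. Part (c) reaches the order $\log x$ of the longest gaps in $\E$ in the published literature \cite{Ric,DEKKM}, and a range of larger order would produce longer gaps.

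The analytic input is a uniform version of McGrath's theorem \cite{McG} that a large tuple, divided into bins, can have a sum of two squares in every bin. Call a system of linear forms $L_i(n)=A_in+B_i$ \emph{regular} if
\begin{itemize}
\item $A_i,B_i$ are coprime positive integers with $4\mid A_i$ and $B_i\equiv1\bmod4$;
\item the \emph{determinants} $A_iB_j-A_jB_i$ ($i\ne j$) are nonzero;
\item no prime $\ell\equiv3\bmod4$ divides $\prod_iL_i(n)$ for all $n$.
\end{itemize}

\begin{proposition}\label{prop:bins}
There is an absolute integer constant $C_1$ with the following property. Let $L_1,\dots,L_k$ be a regular system, divided into $b$ bins of $K\ge m^2(2b)^{C_1}$ forms each, where $m\ge1$. Let $H\ge2$, $w\ge10k$ and
\begin{equation}\label{eq:range}
\log X\ge C_1(\log H+w+k\log w).
\end{equation}
Suppose that $A_i\le H$ and $B_i\le HX$, that no $A_i$ has a prime factor above $w$, and that no determinant has a prime factor in $(w,X^{1/2}]$. Then for at least
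\[
X(C_1\log X)^{-k/2}\ge X^{0.99}
\]
integers $0\le n<X$, every bin contains at least $m$ forms with $L_i(n)\in\E$, and no $L_i(n)$ has a prime factor $\ell\equiv3\bmod4$ below $X^{1/(C_1k)}$.
\end{proposition}

As explained in \cite{KK1}, such a result does not by itself give a third run, because a bin may contain too many sums of two squares. We remove the surplus by working with \emph{rational} points that have distinct prime denominators. After seeing which points are sums of two rational squares, we clear exactly one denominator in each bin. The remaining points are then not integers. Rescaling linear forms after the sieve has been applied is in the spirit of Heath-Brown \cite{HB} and of Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY}. To preserve the pattern, all the possible multipliers must be congruent modulo $q$, and we show that they can be taken not much larger than $q$.

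Two natural statements remain beyond this argument. One is Theorem \ref{thm:prime}(c) with no exceptions. Distinct congruent multipliers differ by at least $q$, which is why our intervals have length about $q^2$. The other is Theorem \ref{thm:main}(a) with $Y$ polynomial in $r$. We also prove no asymptotic formula and do not prescribe the exact gaps; for the latter problem see \cite{Fre}.

\section{Results for two runs: proof of Theorem \ref{thm:two}}

We assume Proposition \ref{prop:bins} for now and prove it in Section \ref{sec:sieve}.

\subsection{Notation}
Primes $\equiv1\bmod4$ are \emph{split} and primes $\equiv3\bmod4$ are \emph{inert}. The letter $\ell$ always denotes an inert prime, so a positive integer $n$ lies in $\E$ exactly when every valuation $v_\ell(n)$ is even. We write $\chi$ for the nontrivial character modulo $4$ and $R(n)=\sum_{d\mid n}\chi(d)$, which is a quarter of the number of representations of $n$ as a sum of two squares. The letter $C$ denotes a large absolute constant that may change from line to line.

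We use the fundamental lemma of the sieve in the following form.

\begin{lemma}\label{lem:FL}
There is an absolute $C_0$ such that for $\kappa\ge1$, $z\ge2$ and $s\ge C_0\kappa$ there are weights $|\lambda_d^\pm|\le1$, supported on squarefree $d\le z^s$ composed of primes below $z$, with
\[
\sum_d\lambda_d^-\prod_{p\mid d}x_p\le\prod_{p<z}(1-x_p)\le\sum_d\lambda_d^+\prod_{p\mid d}x_p\qquad(0\le x_p\le1).
\]
If $x_p\le\min(\kappa/p,1/2)$ for all $p$, both sums equal the product up to a relative error of at most $e^{C_0\kappa-s}$.
\end{lemma}

This is \cite[Lemma 6.8]{FI}, applied in dimension $2\kappa$ with the constant in the dimension condition of size $e^{O(\kappa)}$. The inequalities extend from $x_p\in\{0,1\}$ to $[0,1]$ because each expression is affine in each $x_p$. Taking $s=C_0\kappa+2$ gives the following.
\begin{quote}
(S) For each $p<z$, strike out a proportion $x_p\le\min(\kappa/p,1/2)$ of the classes modulo $p^2$. In any interval of length at least $z^{C\kappa}$, the proportion of surviving integers is between half and twice $\prod_{p<z}(1-x_p)$.
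\end{quote}
Indeed, the remainders total at most $z^{3s}$, and the product is at least $z^{-2\kappa}$.

\subsection{Clusters}
Divide $\{1,\dots,k\}$ into $b$ bins of $K$ consecutive indices. To each index attach an admissible class $\alpha_i\bmod q$, its \emph{label}, and a \emph{denominator} $p_i$. The denominators are either all $1$, or distinct split primes not dividing $q$. Put $P=\max p_i$ and $Q=4q^*$, where $q^*$ is formed from the labels.

Choose $m_i\in\E$ with $m_i\equiv p_i\alpha_i\bmod q$. Then $\min(v_\ell(m_i),v_\ell(q^*))$ is even for all $\ell$, since $v_\ell(m_i)$ is even, and so is $v_\ell(q^*)$ whenever $v_\ell(m_i)\ge v_\ell(q)$. If $v_2(m_i)>v_2(q)$, add $q^*$ or $3q^*$ to $m_i$, whichever leaves its odd part $\equiv1\bmod4$. In all cases $g_i=(m_i,Q)$ now divides $q^*$ and lies in $\E$, and $m_i/g_i\equiv1\bmod 4$. Define $u_i^0\in[1,p_iQ]$ by $u_i^0\equiv m_i\bmod Q$ and $u_i^0\equiv1\bmod p_i$, and let
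\[
L_i^0(n)=(p_iQn+u_i^0)/g_i.
\]
This form satisfies the first condition of regularity.

Given integers $0\le s_1<\dots<s_k<T$, put $y=QT$ and
\[
u_i=u_i^0+p_iQs_i,\qquad L_i(n)=L_i^0(n+s_i),\qquad \xi_i(n)=Qn+\frac{u_i}{p_i}=\frac{g_iL_i(n)}{p_i}.
\]
The rational number $\xi_i(n)$ has exact denominator $p_i$, and
\begin{equation}\label{eq:cluster}
Qn<\xi_1(n)<\dots<\xi_k(n)\le Qn+y,\qquad g_iL_i(n)\equiv p_i\alpha_i\bmod q.
\end{equation}
The determinants are nonzero and divide the numbers $Q(p_iu_j-p_ju_i)$. Hence all primes dividing a determinant or a leading coefficient are at most $P^2y$. We call these data a \emph{cluster of length $y$} if the $L_i$ are regular. Only the third condition needs checking, and only for $\ell\le k$.

\subsection{Making the sums of two squares consecutive}
Fix a cluster with $K\ge m^2(2b)^{C_1}$ and a nonempty set $\cF$ of positive integers not exceeding $F$. Put
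\[
Z=|\cF|FP^2y.
\]
Call $n$ \emph{full} if each bin has at least $m$ indices with $L_i(n)\in\E$. Call $n$ \emph{clean} if, for every $f\in\cF$, each element of $\E$ in the \emph{window} $(fQn,fQn+fy]$ is one of the numbers $f\xi_i(n)$. A class $n_0\bmod V$ is \emph{clearing} if all its nonnegative members are clean and $V$ is coprime to $\prod_iL_i(n_0)$. The first part of the next lemma is the congruence argument of \cite{BFT,KK1}, applied to several windows at once.

\begin{lemma}\label{lem:clear}
\leavevmode
\begin{enumerate}[(a)]
\item There is a clearing class for which $\log V$ and all prime factors of $V$ are $O(Z\log Z)$.
\item Suppose there is a clearing class modulo $V$, that $w\ge10Z$ bounds the prime factors of $V$, and that $\log x\ge C(\log V+w+k\log w)$. Then at least $x^{0.98}$ integers $n\ge0$ are full and clean and have all their windows in $(0,x]$.
\end{enumerate}
In particular, the conclusion of (b) holds whenever $\log x\ge CZ\log Z$.
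\end{lemma}

\begin{proof}
Call $(f,h)$ \emph{unwanted} if $f\in\cF$, $1\le h\le fy$, and $h/f\ne u_i/p_i$ for all $i$. There are at most $Z$ such pairs. Give each its own inert prime $\ell$ with $Z<\ell\ll Z\log Z$, and require
\begin{equation}\label{eq:kill}
fQn+h\equiv\ell\bmod{\ell^2}.
\end{equation}
These congruences define a class in which every $n\ge0$ is clean. The integer
\[
p_i(fQn+h)-fg_iL_i(n)=p_ih-fu_i
\]
is nonzero and has absolute value at most $Z$, so $\ell\nmid L_i(n)$. This proves (a).

For (b), take $0\le n_0<V$. The forms $L_i(n_0+Vn')$ are regular in $n'$, with coefficients at most $H=2PyV$. Apply Proposition \ref{prop:bins} with $X=x/(4FQV)\ge x^{0.99}$. The last assertion follows because $k\le T\le Z$.
\end{proof}

An integer lies in at most $|\cF|T\le Z$ windows. Therefore, if each $n$ in (b) has a string with pattern $\ba$ in one of its windows, we obtain at least $x^{0.98}/Z\ge x^{9/10}$ distinct strings, each of diameter at most $Z$.

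\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $b=2$, $m=r$, $K=4^{C_1}r^2$, $p_i=1$ and $\cF=\{1\}$. Label the first bin by $a$ and the second by $a'$, using a single form $L^0$ for each bin.

Start with candidate shifts $s\in[0,T/2)$ for the first bin and $s\in[T/2,T)$ for the second. For each $\ell\le k$ in turn, choose $n_\ell\bmod\ell$ and delete the candidates with $\ell\mid L^0(n_\ell+s)$. On average over $n_\ell$, the two deleted proportions add up to at most $2/\ell$, so we can ensure that neither exceeds $2/\ell$. As $\prod_{\ell\le k}(1-2/\ell)\gg1/\log k$, some $T\ll K\log K$ leaves $K$ candidates in each bin. They form a cluster with $Z\ll q^*r^2\log 2r$.

If $n$ is full and clean, the elements of $\E$ in its window are at least $r$ numbers $\equiv a$, followed by at least $r$ numbers $\equiv a'$. The pattern $\ba$ occurs around the point of transition, and Lemma \ref{lem:clear} finishes the proof.
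\end{proof}

\section{Arbitrary tuples: proof of Theorem \ref{thm:main}}

In this section and the next, our clusters have $b=r$, $m=1$, $K=(2r)^{C_1}$ and $k=rK$, and the denominators are distinct split primes. A \emph{transversal} is a set $S$ containing one index from each bin, and $e_S=\prod_{i\in S}p_i$. A \emph{system of multipliers} assigns to each of the $K^r$ transversals a number $f_S\in\E$ such that
\[
p_i\mid f_S\iff i\in S.
\]
We take $\cF$ to be the set of the $f_S$.

\begin{lemma}\label{lem:select}
If $n$ is full and clean, then for some transversal $S$ the window of $f_S$ contains $r$ consecutive sums of two squares with pattern $[f_S\alpha_i]_{i\in S}$.
\end{lemma}

\begin{proof}
Choose $S$ with $L_i(n)\in\E$ for all $i\in S$. For $i\in S$, the number $f_S\xi_i(n)=(f_S/p_i)g_iL_i(n)$ lies in $\E$, and it is $\equiv f_S\alpha_i\bmod q$ by \eqref{eq:cluster}. For $i\notin S$, the number $f_S\xi_i(n)$ is not an integer. Since $n$ is clean, the window contains no other element of $\E$.
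\end{proof}

\subsection{Small congruent multipliers}

\begin{lemma}\label{lem:mult}
There are denominators $p_i\ll k^2+\log q$, a reduced class $\lambda\bmod q$, and a system of multipliers with $f_S\equiv\lambda\bmod q$ and $f_S\le q(r\log3q)^{Cr}$ for all $S$.
\end{lemma}

\begin{proof}
Choose the $p_i$ among the split primes in $(P_0,2P_0]$ not dividing $q$, where $P_0=C(k^2+\log q)$. Then $\sum1/p_i\le1/4$. Let $q_1=4q$, and let $G$ be the group of reduced classes $c\bmod q_1$ with $c\equiv1\bmod4$. Fix a smooth function $\Phi\ge0$, not identically zero, supported in $[1/2,1]$ and with Mellin transform $\widetilde\Phi$. For $U>0$ and $c\in G$, put
\[
\Sigma(U,c)=\sum_{f\equiv c\bmod q_1}R(f)\Phi(f/U)
=\frac1{\varphi(q_1)}\sum_{\psi\bmod q_1}\frac{\overline\psi(c)}{2\pi i}\int_{(2)}L(s,\psi)L(s,\psi\chi)\widetilde\Phi(s)U^s\,ds.
\]
Move to the line $\Re s=1/2$. The poles for the principal character $\psi_0$ and for $\chi\psi_0$ give
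\[
\Sigma(U,c)=\gamma U+\mathcal R(U,c),\qquad \gamma=\frac{2L(1,\chi\psi_0)\widetilde\Phi(1)}{q_1}\gg\frac1{q\log3q}.
\]
The fourth moment estimate \cite[Theorem 10.1]{Mon} states that, for $T\ge2$,
\[
\sum_{\psi\bmod d\text{ primitive}}\int_{-T}^T|L(\tfrac12+it,\psi)|^4\,dt\ll\varphi(d)T(\log dT)^4.
\]
For a character of conductor $q_1/d$, the missing Euler factors cost at most $\prod_{p\mid d}(1+p^{-1/2})^4$. Since $\sum_{d\mid q_1}d^{-1}\prod_{p\mid d}(1+p^{-1/2})^4\ll\log q_1$, the same moment over all characters modulo $q_1$ is $O(qT(\log q_1T)^5)$. Orthogonality and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:variance}
\sum_{c\in G}|\mathcal R(U,c)|^2\ll U(\log3q)^C.
\end{equation}

Call $c$ \emph{bad} if it contains no $f\in\E$ with $f\le U$ coprime to $p_1\cdots p_k$. As $R(p_if)\le2R(f)$, a bad class satisfies $\Sigma(U,c)\le2\sum_i\Sigma(U/p_i,cp_i^{-1})$, and hence
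\[
\tfrac12\gamma U\le|\mathcal R(U,c)|+2\sum_i|\mathcal R(U/p_i,cp_i^{-1})|.
\]
By \eqref{eq:variance}, the proportion of bad classes is $O(k^2q(\log3q)^C/U)$. This is less than $K^{-r}$ for some $U\ll K^rk^2q(\log3q)^C$. So there is $\lambda\in G$ for which no class $\lambda e_S^{-1}$ is bad. Let $f_S$ be $e_S$ times the corresponding $f$. Then $f_S\le(2P_0)^rU$, which is of the required size.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Use the data of Lemma \ref{lem:mult}, and label the $j$th bin by $\lambda^{-1}a_j$. These labels are admissible, since $\lambda^{-1}$ is a power of the admissible class $\lambda$, and they have the same $q^*$ as $\ba$. By (S), every interval of length $k^C$ contains an $s$ for which $L_i^0(s)$ has no inert prime factor $\ell\le k$. Choosing the $s_i$ from successive intervals gives a cluster with $T\le k^{C}$, and so
\[
Z\le qq^*(r\log3q)^{Cr}.
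\]
Every string from Lemma \ref{lem:select} has pattern $\ba$. The result follows from Lemma \ref{lem:clear} and the remark after it.
\end{proof}

\subsection{Averaging over clusters}
To obtain a proportion of $N(x)$ we vary the cluster, following Maynard \cite{May} and Kimmel and Kuperberg \cite{KK2}. We let the labels vary as well, which will give the sharp range in Theorem \ref{thm:prime}(b).

\begin{lemma}\label{lem:count}
Fix denominators and a system of multipliers $f_S\le F$. Let $\mathcal V$ be a set of at least $\theta Q^k$ label vectors, all with the same $Q$, where $0<\theta\le1$. Put $\Lambda=\theta^{-1}F(kP)^{Ck^2}$ and suppose $\sqrt{\log x}\ge Q\Lambda^2$. Then at least $\Lambda^{-2k}N(x)$ of the $E_n\le x$ begin a string with pattern $[f_S\alpha_i]_{i\in S}$, for some $\alpha\in\mathcal V$ and some transversal $S$.
\end{lemma}

\begin{proof}
Let $W_0=\prod_{\ell\le k}\ell\le4^k$. Choose $T$ divisible by $kW_0$ so that $y=QT$ satisfies
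\[
(\log x)^{1/4}\le\frac{\sqrt{\log x}}{2\Lambda}\le y\le\frac{\sqrt{\log x}}\Lambda.
\]
For each $\alpha\in\mathcal V$, take all choices of $s_i\in[(i-1)T/k,iT/k)$ with $(L_i^0(s_i),W_0)=1$. This gives at least $\theta(y/(kW_0))^k$ clusters, with distinct vectors $u=(u_i)$. Apply Proposition \ref{prop:bins} to each, with $X=x/(2FQ)$, $H=\log x$ and $w=\sqrt{\log x}$. We obtain at least
\[
\mathcal N=\theta(k4^kC_1)^{-k}Xy^k(\log x)^{-k/2}
\]
pairs $(n,u)$. In each pair $n$ is full, and its windows lie in $(0,x]$.

Put $z=X^{1/(Ck)}$ with $C\ge C_1$. Call an integer \emph{sifted} if no $\ell<z$ divides it exactly once. Elements of $\E$ are sifted, and so are the numbers $p_iQn+u_i=g_iL_i(n)$ for each of our pairs. Call a pair \emph{crowded} if $fQn+h$ is sifted for some $f\in\cF\cup\{p_1,\dots,p_k\}$ and some $1\le h\le fy$ with $h/f$ different from every $u_i/p_i$.

To bound the number of crowded pairs, fix $f$. We count all $(n,u,h)$ with $0\le n<X$, $1\le u_i\le p_iy$ and $1\le h\le fy$ such that the $k+1$ ratios $u_i/p_i,h/f$ are distinct and the numbers
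\begin{equation}\label{eq:numbers}
p_1Qn+u_1,\ \dots,\ p_kQn+u_k,\ fQn+h
\end{equation}
are sifted. Let $W=\prod_{\ell<y^{1/C}}\ell^2\le X^{1/2}$, and fix $n\bmod W$. The primes dividing $W$ impose separate conditions on $u_1,\dots,u_k,h$. By (S), at most
\[
P^kFy^{k+1}(C/\log\log x)^{(k+1)/2}
\]
choices of $(u,h)$ survive. For each choice, the forms \eqref{eq:numbers} have $k+1$ distinct roots modulo every $\ell>\log x$, because $PFy\le\log x$. By (S) for the primes $\log x<\ell<z$, at most
\[
\frac XW\Bigl(\frac{Ck\log\log x}{\log x}\Bigr)^{(k+1)/2}
\]
values of $n$ in our class survive. Summing over the classes and over $f$, the number of crowded pairs is at most
\[
F(kP)^{Ck}Xy^{k+1}(\log x)^{-(k+1)/2}\le\mathcal N/2,
\]
provided the constant in $\Lambda$ is large enough.

In an uncrowded pair, $n$ is clean. Moreover, $n$ belongs to no other pair $(n,u')$. For if $u_i'\ne u_i$, then $f=p_i$ and $h=u_i'$ would show that $(n,u)$ is crowded, since $u_i'/p_i$ has exact denominator $p_i$. Lemma \ref{lem:select} therefore applies to at least $\mathcal N/2$ different $n$. An integer lies in at most $K^rT$ windows, so the number of distinct strings is at least
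\[
\frac{\mathcal NQ}{2K^ry}\ge\frac{\theta(k4^kC_1)^{-k}}{4FK^r}(2\Lambda)^{1-k}\frac x{\sqrt{\log x}}\ge\Lambda^{-2k}N(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Apply Lemma \ref{lem:count} to the multipliers and the single label vector used in part (a), with $\theta=Q^{-k}$. Since $k\le r^C$ and $Q\le4q^2$, we have $\Lambda^{2k}\le(2q)^{r^C}$.
\end{proof}

\section{Prime moduli: proof of Theorem \ref{thm:prime}}

In this section implied constants may depend on $r$ and $\beta$. For bounded $q$ the theorem follows from Theorem \ref{thm:main}, so we assume that $q$ is large. All labels are nonzero, so $Q=4q$ and $g_i=1$. We first remove the logarithm from Lemma \ref{lem:clear}(a), by adapting Richards's construction of long gaps \cite{Ric} so that it spares the cluster.

\begin{lemma}\label{lem:richards}
Suppose $P,T\ll1$, $F\ll q$, and every $f\in\cF$ is $\equiv1\bmod4$. Then there is a clearing class for which $\log V$ and all prime factors of $V$ are $O(Z)$. Consequently the conclusion of Lemma \ref{lem:clear}(b) holds once $\log x$ exceeds a constant multiple of $Z$.
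\end{lemma}

\begin{proof}
For some $\eta\gg1$ there is an integer $t\in[1,q]$ with $t\equiv3\bmod4$ such that none of the numbers $t_i=p_it+4u_i$ has an inert prime factor below $q^\eta$. To see this, note that $t\equiv16qn\bmod\ell$ gives $t_i\equiv4L_i(n)\bmod\ell$. Regularity thus provides a suitable class for $t$ modulo each $\ell\le2k$, and (S) handles the remaining primes. Since $t_i\ll q$, only $O(1)$ inert primes divide $qt_1\cdots t_k$, and all of them are at least $q^\eta$.

Let $V_1$ be the product, over all other $\ell\le5Z$, of the least power of $\ell$ exceeding $5Z$. Then $\log V_1\ll Z$. Require $16qn\equiv t\bmod V_1$, which makes each $L_i(n)$ coprime to $V_1$. For an unwanted pair $(f,h)$ we have
\[
4(fQn+h)\equiv ft+4h\bmod{V_1}.
\]
The right side lies in $[1,5Z]$ and is $\equiv3\bmod4$, so some $\ell$ divides it to an odd power. If $\ell\mid V_1$, then $\ell$ divides $fQn+h$ to the same power, and $fQn+h\notin\E$.

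For the remaining pairs, $ft+4h$ is divisible by one of the $O(1)$ omitted primes. There are $O(Zq^{-\eta})$ such pairs, which is $o(Z/\log Z)$ because $q\le Z\ll q^2$. Treat them as in \eqref{eq:kill}, using distinct inert primes in $(5Z,10Z]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}(a)]
Let $p_1,\dots,p_k$ be the first $k$ split primes and $D$ their product. We find multipliers of size $O(q)$ by a second use of Proposition \ref{prop:bins}, with one bin for each transversal.

Put $K'=(2K^r)^{C_1}$ and $k'=K^rK'$. Let $v$ run over the $K'$ smallest positive integers with $v\equiv q\bmod4$ and $(v,D\cdot k'!)=1$. The bin of $S$ consists of the forms
\[
L_{S,v}(n)=(4D/e_S)n+qv.
\]
This system is regular: the coefficients are coprime, $qv\equiv1\bmod4$, the numbers $e_Sv$ are distinct, and the values at $n=0$ have no prime factor up to $k'$. Each determinant is $q$ times a bounded integer. So Proposition \ref{prop:bins} applies with $X=q$ and $H,w\ll1$. It gives an integer $0<n<q$ and, for each $S$, a $v$ with $L_{S,v}(n)\in\E$. The numbers
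\[
f_S=e_SL_{S,v}(n)=4Dn+qe_Sv
\]
form a system of multipliers. They are $O(q)$, they are $\equiv1\bmod4$, and they lie in the nonzero class $\lambda=4Dn\bmod q$.

Now repeat the proof of Theorem \ref{thm:main}(a) with these multipliers. We have $Z\ll q^2$, and Lemma \ref{lem:richards} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}(b) and (c)]
Let $\mathcal A$ be any set of at least $\beta(q-1)^r$ tuples of nonzero classes. We use the bounded multipliers $f_S=e_S$, and choose the labels so that every possible outcome lies in $\mathcal A$. The argument is the one behind Erd\H{o}s's theorem on complete $r$-partite hypergraphs \cite{Erd}.

Fix disjoint sets $\mathcal P_1,\dots,\mathcal P_r$ of $J$ split primes each, where $J=\lceil2k^2\beta^{-K^r}\rceil$. For each $i$ in the $j$th bin, choose $(p_i,\alpha_i)$ independently and uniformly from $\mathcal P_j\times(\ZZ/q\ZZ)^\times$. For a single transversal $S$, the event
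\begin{equation}\label{eq:inA}
[e_S\alpha_i]_{i\in S}\in\mathcal A
\end{equation}
has probability at least $\beta$. Suppose we replace one of the random variables in an event by $K$ independent copies, and require the event for every copy. By Jensen's inequality, the new probability is at least the $K$th power of the old one. Doing this for each bin in turn shows that \eqref{eq:inA} holds for all $S$ with probability at least $\beta^{K^r}$.

Two of the $p_i$ coincide with probability at most $k^2/J\le\beta^{K^r}/2$. We may therefore fix distinct $p_i\ll1$ for which a set $\mathcal V$ of $\gg q^k$ label vectors satisfies \eqref{eq:inA} for all $S$.

Lemma \ref{lem:count} applies with $\theta\gg1$ and $\Lambda\ll1$. For $q\le c\sqrt{\log x}$ it gives
\[
\sum_{\ba\in\mathcal A}N(x;q,\ba)\ge c_0N(x),\qquad c_0=c_0(r,\beta)>0.
\]
If $c\le c_0$, then $\mathcal A$ cannot consist only of tuples violating the bound in (b). This proves (b).

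For (c), take one vector in $\mathcal V$ and a cluster with these labels and $T\ll1$. Then $Z\ll q$. By Lemmas \ref{lem:richards} and \ref{lem:select}, some tuple in $\mathcal A$ occurs below $x$ when $q\le c\log x$.
\end{proof}

\section{Sums of two squares in every bin: proof of Proposition \ref{prop:bins}}\label{sec:sieve}

Like McGrath \cite{McG}, we use a second moment and weight each form by a damped version of $R$, an idea due to Hooley \cite{Hoo}. Using Lemma \ref{lem:FL} in place of the Maynard--Tao weights makes every main term an Euler product, and this lets us follow the dependence on $k$.

\subsection{Correlations of $R$}
For nonzero $n\in\ZZ_p$ put $R_p(n)=\sum_{j=0}^{v_p(n)}\chi(p^j)$. Then $R_p\ge0$, $R_2=1$ and $R=\prod_pR_p$. Integrals over $\ZZ_p$ use Haar probability measure, and products over $p$ are taken in increasing order. The next lemma is a version of Estermann's classical formula for correlations of $R$.

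\begin{lemma}\label{lem:corr}
Let $X,H\ge2$. Let $L_i(n)=A_in+B_i$, $i=1,2$, be non-proportional forms with $1\le A_i\le H$, $1\le B_i\le HX$, $4\mid A_i$ and $B_i\equiv1\bmod4$. For $I\subseteq\{1,2\}$,
\[
\sum_{0\le n<X}\prod_{i\in I}R(L_i(n))=2^{|I|}X\prod_p\int_{\ZZ_p}\prod_{i\in I}R_p(L_i(t))\,dt+O(H^CX^{9/10}).
\]
\end{lemma}

\begin{proof}
Let $\eta(a,d)$ count the solutions of $u^2+v^2\equiv a\bmod d$. Tolev \cite{Tol} proved that, uniformly in $a$, $d$ and $U\ge2$,
\begin{equation}\label{eq:tolev}
\sum_{\substack{n\le U\\ n\equiv a\bmod d}}R(n)=\frac{\pi\eta(a,d)}{4d^2}U+O\bigl((d^{1/2}+U^{1/3})(a,d)^{1/2}\tau(d)^4\log^4U\bigr).
\end{equation}
For odd $p$, the image of Haar measure under $u^2+v^2$ has density $(1-\chi(p)/p)R_p(n)$. Indeed, by Hensel's lemma the pairs not both divisible by $p$ contribute $1-\chi(p)/p$ when $p\nmid n$, and $1+\chi(p)$ times this when $p\mid n$. The other pairs contribute the density at $n/p^2$, and the claim follows by induction on $v_p(n)$. At $p=2$ the density on $1+4\ZZ_2$ is $2$. As $\pi/4=\prod_p(1-\chi(p)/p)^{-1}$, we get
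\begin{equation}\label{eq:local}
\frac{\pi\eta(a,d)}{4d}=2\prod_p\int_{\ZZ_p}R_p(dt+a)\,dt\qquad(4\mid d,\ a\equiv1\bmod4).
\end{equation}
This proves the lemma for $|I|=1$, and the case $I=\emptyset$ is trivial.

Let $|I|=2$, put $\Delta=A_1A_2|A_1B_2-A_2B_1|\le H^4X$, and let $\varepsilon>0$ be small. Since $L_2(n)\equiv1\bmod4$,
\[
R(L_2(n))=2\sum_{e\mid L_2(n),\ e^2<L_2(n)}\chi(e),
\]
apart from an error $O(1)$ for the $O((HX)^{1/2})$ values of $n$ at which $L_2(n)$ is a square. The condition $e\mid L_2(n)$, if soluble, places $L_1(n)$ in a class $a$ modulo $d=A_1e/(e,A_2)$, where $(a,d)\le A_1(e,\Delta)$. Apply \eqref{eq:tolev} and \eqref{eq:local} for each $e\le(2HX)^{1/2}$. Since $\sum_{e\le U}(e,\Delta)\le U\tau(\Delta)$, our sum equals
\begin{equation}\label{eq:hyperbola}
4\int_0^X\sum_{e^2<L_2(t)}\chi(e)\sigma(e)\,dt+O(H^CX^{5/6+\varepsilon}),
\end{equation}
where
\[
\sigma(e)=\prod_p\sigma_p(v_p(e)),\qquad\sigma_p(j)=\int_{p^j\mid L_2(t)}R_p(L_1(t))\,dt.
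\]

For $p\nmid\Delta$ we have $\sigma_p(0)=(1-\chi(p)/p)^{-1}$ and $\sigma_p(j)=p^{-j}$ for $j\ge1$. Writing $e=e_1e_2$ with $e_1\mid\Delta^\infty$ and $(e_2,\Delta)=1$, it follows that
\[
\sigma(e)=\sigma(e_1)\frac{\vartheta(e_2)}{e_2},\qquad\vartheta(e_2)=\sum_{g\mid e_2}\frac{\mu(g)\chi(g)}g.
\]
For every $p$,
\[
\int_{\ZZ_p}R_p(L_1(t))^2\,dt\le\sum_{j\ge0}(2j+1)\frac{(A_1,p^j)}{p^{j}}\le6p^{v_p(A_1)}.
\]
The Cauchy--Schwarz inequality at each $p\mid\Delta$ then gives $\sigma(e_1)\ll H^CX^\varepsilon e_1^{-1/2}$. Expanding $\vartheta$ shows that $\sum_{e_2\le U}\chi(e_2)\vartheta(e_2)\ll\tau(\Delta)\log2U$ for $U\ge1$. By partial summation, $\sum_{e_2>U}\chi(e_2)\vartheta(e_2)/e_2\ll\tau(\Delta)U^{-1/4}$ for all $U>0$. Hence
\[
\sum_{e>U}\chi(e)\sigma(e)\ll H^CX^{2\varepsilon}U^{-1/4}\sum_{e_1\mid\Delta^\infty}e_1^{-1/4}\ll H^CX^{3\varepsilon}U^{-1/4}.
\]
Completing the series in \eqref{eq:hyperbola} thus costs $O(H^CX^{7/8+3\varepsilon})$. The series over $e_2$ is $L(1,\chi)$ times an absolutely convergent Euler product, so the complete series equals its Euler product. The factor at $p$ is $\sum_j\chi(p^j)\sigma_p(j)=\int_{\ZZ_p}R_p(L_1(t))R_p(L_2(t))\,dt$, as required.
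\end{proof}

\subsection{Proof of Proposition \ref{prop:bins}}
We choose absolute constants in the following order: $\delta$ small, $C_2$ large, and $C_1$ larger still. The inequality $(C_1\log X)^{k/2}\le X^{0.01}$ then follows from \eqref{eq:range}. Let $\nu(\ell)\le\min(k,\ell-1)$ be the number of roots of $\prod L_i$ modulo $\ell$. Treating $\ell\le2k$ and $\ell>2k$ separately, Mertens's theorem for progressions gives
\begin{equation}\label{eq:product}
\prod_{\ell<X}\Bigl(1-\frac{\nu(\ell)}\ell\Bigr)\ge e^{-O(k)}(\log X)^{-k/2}.
\end{equation}

\medskip\noindent\emph{Step 1: primes up to $w$.}
For each split $p\le w$ choose $j_p$ with $w^2<p^{j_p}\le w^3$. Let $W$ be the product of these powers and of all $\ell\le w$, so that $\log W\ll w$. Call $c\in[0,W)$ \emph{good} if no $L_i(c)$ is divisible by any $\ell\le w$ or any $p^{j_p}$. The proportion of good $c$ is at least $\frac12\prod_{\ell\le w}(1-\nu(\ell)/\ell)$.

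Fix a good $c$ and put $M_i(n)=L_i(c+Wn)/(L_i(c),W)$. We have divided by a product of split primes, which changes neither membership in $\E$ nor the class modulo $4$. No prime $p\le w$ divides any value of $M_i$. Each $M_i$ has exactly one root modulo each $p>w$, and these roots are distinct if $p\le X^{1/2}$. From now on $0\le n<X':=\lfloor X/W\rfloor$.

\medskip\noindent\emph{Step 2: the weights.}
Put
\[
D=X^\delta,\qquad z=D^{1/(C_2k)},\qquad v=D^{1/(C_2\log2b)},
\]
so that $w<z\le v$ and $z\ge X^{1/(C_1k)}$. Let $\Omega$ be the set of $n$ for which no $\ell<z$ divides $\prod M_i(n)$. For split $p\in(w,v)$, let $h_p(n)$ be $1$, $1/2$ or $0$ according as $v_p(n)$ is $0$, $1$ or larger. Define
\[
\rho_i(n)=R(M_i(n))\prod_{\substack{w<p<v\\ p\text{ split}}}h_p(M_i(n)).
\]
This vanishes unless $M_i(n)\in\E$. We have $R_\ell\le1$ and $R_ph_p\le1$, and $M_i(n)\le X^2$ has at most $2\log X/\log v$ prime factors $p\ge v$, counted with multiplicity. Therefore
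\[
0\le\rho_i(n)\le\rho^*:=(2b)^{2C_2/\delta}.
\]

\medskip\noindent\emph{Step 3: the moments.}
For $|I|\le2$ write
\[
\Sigma_I:=\sum_{n\in\Omega}\prod_{i\in I}\rho_i(n)=\sum_n\prod_{i\in I}R(M_i(n))\prod_p(1-x_p(n)).
\]
Here $x_\ell(n)$ is the indicator of $\ell\mid\prod_{i\le k}M_i(n)$ for $w<\ell<z$, while $x_p(n)=1-\prod_{i\in I}h_p(M_i(n))$ for split $p\in(w,v)$, and $x_p=0$ otherwise. Each $x_p$ has period $p^2$. Let $\bar x_p$ be its mean over $\ZZ_p$ with respect to the weight $\prod_{i\in I}R_p(M_i(t))$. Then
\[
\bar x_\ell\le\frac{k/\ell}{1-2/\ell}\le\frac{2k}\ell,\qquad\bar x_p\le2\Bigl(\frac1p+\frac1{p-1}\Bigr)\le\frac5p\quad(p\text{ split}),
\]
and these means are at most $1/2$ because $w\ge10k$.

Apply Lemma \ref{lem:FL} with level $D$ separately to the product $\Pi_1$ of $1-x_p(n)$ over inert primes, with $\kappa=2k$, and to the product $\Pi_2$ over split primes, with $\kappa=5$. We combine the resulting bounds $\Pi_j^\pm$ by the vector sieve inequality of Br\"udern and Fouvry \cite{BF}:
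\[
\Pi_1^-\Pi_2^++\Pi_1^+\Pi_2^--\Pi_1^+\Pi_2^+\le\Pi_1\Pi_2\le\Pi_1^+\Pi_2^+.
\]
Each term of the outer expressions involves $\prod_{p\mid d}x_p(n)$ for some $d\le D^2$. Split $n$ into classes modulo $d^2$ and apply Lemma \ref{lem:corr}. The main term for $d$ is the main term for $d=1$ multiplied by $\prod_{p\mid d}\bar x_p$. The errors total $O((HWD)^CX^{9/10})=O(X^{0.95})$. Applying the last assertion of Lemma \ref{lem:FL} to the $\bar x_p$, we find
\begin{equation}\label{eq:moments}
\Sigma_I=(1+O(\epsilon))\,2^{|I|}X'\prod_p\int_{\ZZ_p}(1-x_p(t))\prod_{i\in I}R_p(M_i(t))\,dt+O(X^{0.95}),
\end{equation}
where $\epsilon=e^{(2C_0-C_2)k}+e^{5C_0}(2b)^{-C_2}+X^{-0.01}$. Our choice of constants makes $b\epsilon$ as small as we wish.

The local factor in \eqref{eq:moments} is $1$ for $p\le w$, and $1-k/\ell$ for $w<\ell<z$. At any other prime where the roots of the $M_i$, $i\in I$, are distinct, it is $1+|I|\gamma_p$, with
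\[
\gamma_p=-\frac1{p^2}\quad(p<v\text{ split}),\qquad\gamma_p=\frac{\chi(p)}{p-\chi(p)}\quad\text{otherwise}.
\]
Two given forms share a root at only $O(1)$ primes, all above $X^{1/2}$, and these change the product by a factor $1+O(X^{-1/2})$. Put $M=2\prod(1+\gamma_p)$. By Mertens's theorem for progressions,
\[
M\asymp(\log z/\log v)^{1/2}\gg k^{-1/2}.
\]
Together with \eqref{eq:product}, this shows that the main terms in \eqref{eq:moments} exceed $X^{0.97}$, so the last error can be absorbed. Let $\mathbb E$ denote the average over $\Omega$. Since $1+2\gamma_p\le(1+\gamma_p)^2$, we obtain
\[
|\Omega|\ge\tfrac12X'\prod_{w<\ell<z}\Bigl(1-\frac k\ell\Bigr),\qquad\mathbb E\rho_i=(1+O(\epsilon))M,\qquad\mathbb E\rho_i\rho_j\le(1+O(\epsilon))M^2\quad(i\ne j).
\]

\medskip\noindent\emph{Step 4: filling the bins.}
We also have $\mathbb E\rho_i^2\le2\rho^*M$. For each bin $\mathcal B$, therefore,
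\[
\mathbb E\Bigl(\sum_{i\in\mathcal B}\rho_i-KM\Bigr)^2\le O(\epsilon)K^2M^2+2\rho^*KM.
\]
Now $KM\gg(K/b)^{1/2}\ge m(2b)^{(C_1-1)/2}$, so $KM\ge32bm\rho^*$ for large $C_1$. By Chebyshev's inequality, $\sum_{i\in\mathcal B}\rho_i(n)<KM/2$ for a proportion at most $O(\epsilon)+1/(4b)\le1/(2b)$ of $\Omega$. Thus for at least half of all $n\in\Omega$, every bin has at least $KM/(2\rho^*)\ge m$ indices with $M_i(n)\in\E$.

Summing over the good $c$ gives at least $\frac1{16}X\prod_{\ell<z}(1-\nu(\ell)/\ell)$ integers $c+Wn<X$ with the required properties. The proposition now follows from \eqref{eq:product}.\qed

\end{document}
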